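\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}[1]{\mathrm{SL}_2(#1)}
\newcommand{\GL}[1]{\mathrm{GL}_2(#1)}
\newcommand{\Tr}{\mathrm{Tr}}

\title{Echoes in genus three of all Teichm\"uller curves in genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the Teichm\"uller curves in $\mathcal M_3$ that arise by a covering construction from any given Teichm\"uller curve in $\mathcal M_2$. The case not treated by Le Fils is that of square-tiled surfaces in $\mathcal H(1,1)$, whose $\SL\Z$-orbits were not known. We classify these orbits. This proves the parity conjecture and completes the classification of Teichm\"uller curves in genus two.
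\end{abstract}
\maketitle

\section{Introduction}

\subsection{Teichm\"uller curves}
When the stabiliser in $\SL\R$ of a translation surface is a lattice, its orbit projects to an algebraic curve in $\mathcal M_g$, called a \emph{Teichm\"uller curve}\footnote{As in \cite{LF}, all Teichm\"uller curves are generated by abelian differentials.}. The Teichm\"uller curves generated by covers of this surface are the \emph{echoes} of the first one.

By the work of McMullen \cite{M05,M06}, there are three kinds of Teichm\"uller curves in $\mathcal M_2$: the Weierstrass curves, which come from $\mathcal H(2)$, the curve of the regular decagon, and the curves generated by square-tiled surfaces in $\mathcal H(1,1)$. Le Fils \cite{LF} counted the echoes in $\mathcal M_3$ of the first two kinds. A Weierstrass curve has three echoes if its discriminant is $5$ modulo $8$ and five otherwise, and the decagon curve has three. We treat the third kind, for which even the list of curves was conjectural.

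Let $X\in\mathcal H(1,1)$ be square-tiled, and let $E$ be the quotient of $\C$ by its lattice of absolute periods. Integration gives a map $\pi\colon X\to E$ of some degree $d\geqslant2$. The hyperelliptic involution descends to $E$, where it has four fixed points. The numbers of Weierstrass points above them are $(3,1,1,1)$ if $d$ is odd and $(0,2,2,2)$ if $d$ is even. We take the first of these four points as the origin of $E$. The two zeroes of $X$ are then sent to opposite torsion points $\pm P$, and we denote by $N$ their order. We call $(d,N)$ the \emph{invariants} of the curve generated by $X$.

\begin{theorem}\label{thEchoes}
Let $V\subset\mathcal M_2$ be a Teichm\"uller curve generated by a square-tiled surface in $\mathcal H(1,1)$, with invariants $(d,N)$. The number of echoes of $V$ in $\mathcal M_3$ is given by the table
\[
\begin{array}{c|cc}
 & N\text{ odd} & N\text{ even}\\ \hline
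d\text{ odd} & 3 & 5\\
d\text{ even} & 2 & 4
\end{array}
\]
with two exceptions: it is three if $d=2$ and $N$ is odd, and five if $(d,N)=(6,2)$.
\end{theorem}

Together with \cite{LF}, this gives the number of echoes in $\mathcal M_3$ of every Teichm\"uller curve in $\mathcal M_2$.

\subsection{The parity conjecture}
Most of the work consists in showing that $d$ and $N$ determine the curve.

\begin{theorem}\label{thClass}
Let $d\geqslant2$ and $N\geqslant1$. There is exactly one Teichm\"uller curve with invariants $(d,N)$, unless $(d,N)$ is one of $(2,1)$, $(3,1)$, $(5,1)$, $(2,2)$, $(3,2)$, $(4,2)$, in which case there is none.
\end{theorem}

Let $n=N/\gcd(N,2)$ be the order of the difference $2P$ of the two branch points. The curves with given $d$ and $n$ are the irreducible components of a locus $W_{d^2}[n]\subset\mathcal M_2$, see \cite{D}. Theorem~\ref{thClass} thus proves the \emph{parity conjecture} \cite[Conjecture 1.1]{D}.

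\begin{cor}\label{corParity}
Suppose that $n\geqslant 2$ or $d\geqslant6$. Then $W_{d^2}[n]$ is irreducible if $n$ is even, and has exactly two components if $n$ is odd.
\end{cor}

This was the missing part of the classification of Teichm\"uller curves in $\mathcal M_2$. The lower bound of two components for odd $n$ was known: the parity of $N$ is a form of the spin invariant of \cite{D}, and the use of Weierstrass points goes back to Kani \cite{K} and Hubert--Leli\`evre \cite{HL}. Duryev \cite{D} proved the conjecture for $d\leqslant5$, for $d$ and $n$ prime with $n>(d^3-d)/4$, and for $d$ prime with $n$ sufficiently large. It is taken as a hypothesis in recent work of Jeffreys and Matheus \cite{JM}.

We follow the strategy that McMullen \cite{M05} used in $\mathcal H(2)$: we write surfaces as connected sums of tori, and relate these decompositions by elementary moves. The point of our proof is that the moves can be chosen one prime at a time. It uses no computer calculation.

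\subsection{Square-tiled surfaces}
A square-tiled surface in $\mathcal H(1,1)$ is \emph{primitive} if its absolute periods generate $\Z+i\Z$. It then has $d$ tiles and $n=1$. The first assertion below is the number of orbits conjectured by Zmiaikou \cite{Z}, see \cite[Conjecture 1.4]{JM}.

\begin{cor}\label{corSTS}
For $d\geqslant6$, the primitive square-tiled surfaces with $d$ tiles in $\mathcal H(1,1)$ form exactly two $\SL\Z$-orbits. Their covers of genus three form eight orbits if $d$ is odd, six if $d\geqslant8$ is even, and seven if $d=6$.
\end{cor}

\subsection{Organisation of the article}
Section~\ref{secSplit} describes connected sums and the moves between them, and Section~\ref{secArith} the arithmetic of these moves. We prove Theorem~\ref{thClass} for $n\geqslant2$ in Section~\ref{secTwo} and for $n=1$ in Section~\ref{secOne}. In Section~\ref{secW} we study the action of the affine group on Weierstrass points. We deduce Theorem~\ref{thEchoes} and Corollary~\ref{corSTS} in Section~\ref{secEchoes}.

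\section{Connected sums}\label{secSplit}

\subsection{Conventions}
We identify $\C$ with $\R^2$, and write $\wedge$ for the determinant and $\nu_\ell$ for the $\ell$-adic valuation, with $\nu_\ell(0)=\infty$. From now on $X\in\mathcal H(1,1)$ has lattice of absolute periods $\Z^2$ and rational relative periods. Its area is $d$. Every curve of Theorem~\ref{thEchoes} is generated by such a surface, and two of them generate the same curve exactly when they lie in the same $\SL\Z$-orbit. We freely change coordinates by $\SL\Z$.

\subsection{Splittings}
Let $\Lambda_1,\Lambda_2$ be lattices, and let $v\neq0$ be a vector such that the segment $[0,v]$ embeds in both tori $E_i=\R^2/\Lambda_i$. Slitting the tori along this segment and gluing them crosswise gives a surface in $\mathcal H(1,1)$. We call $(\Lambda_1,\Lambda_2,v)$ a \emph{splitting} of this surface. By a theorem of McMullen \cite{M07}, every surface in $\mathcal H(1,1)$ has a splitting. The two tori play the same role, and we will use symmetric versions of our statements without comment.

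A splitting of $X$ satisfies $\Lambda_1+\Lambda_2=\Z^2$. We define positive integers $A_i$, $\sigma$, $B_i$ and a primitive vector $v_0\in\Z^2$ by
\[
A_i=[\Z^2:\Lambda_i],\qquad v=\frac{\sigma}{n}\,v_0,\qquad v_0\wedge\Lambda_i=B_i\Z .
\]
The \emph{areas} $A_1,A_2$ have sum $d$, and $B_i$ divides $A_i$. We have $\gcd(\sigma,n)=\gcd(B_1,B_2)=1$. The slit is embedded when $\sigma B_i<nA_i$ for $i=1,2$. We write
\[
S(A_1,A_2;x,y)=\bigl(\Z\times A_1\Z,\ A_2\Z\times\Z,\ (x,y)\bigr).
\]

\subsection{Weierstrass points}
The hyperelliptic involution acts on each $E_i$ by $z\mapsto v-z$. The Weierstrass points are therefore the points $(v+\lambda)/2\in E_i$, where $\lambda$ is a non-zero class of $\Lambda_i/2\Lambda_i$. When $A_i$ is even, let $\{0,\xi_i\}$ be the image of $\Lambda_i$ in $(\Z/2\Z)^2$, with possibly $\xi_i=0$. When $A_i$ is odd, let $\xi_i=0$. Set $\xi=\xi_1+\xi_2$.

\begin{lemma}\label{lemN}
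The origin of $E$ is the image of $(v+\xi)/2$. We have $N=n$ if $n$ is odd and $nv\equiv\xi\bmod 2$, and $N=2n$ otherwise.
\end{lemma}
\begin{proof}
The three classes $\lambda$ of $E_i$ reduce modulo $2\Z^2$ to the three non-zero classes if $A_i$ is odd, and to $0,\xi_i,\xi_i$ if $A_i$ is even. If both areas are even, $\xi_1$ and $\xi_2$ are distinct and non-zero. In every case $\xi$ is reached three times if $d$ is odd and never if $d$ is even, and the other classes are reached once or twice respectively. Hence $P=\pm(v+\xi)/2$, and $2P$ has order $n$. The lemma follows.
\end{proof}

\subsection{Changing the splitting}
A \emph{direction} is a primitive vector $u\in\Z^2$ with $r=u\wedge v_0>0$. We only specify it up to sign. In coordinates where $u=(1,0)$, we have
\begin{equation}\label{coords}
\Lambda_i=\langle(w_i,0),(t_i,H_i)\rangle,\qquad v=(x,h),\qquad nh=r\sigma,
\end{equation}
with $w_i,H_i>0$ and $w_iH_i=A_i$. The integers $H_1$ and $H_2$ are coprime. We call $(r;H_1,H_2)$ the \emph{type} of $u$, and say that $u$ is \emph{adapted} if $h\leqslant\min(H_1,H_2)$. Note that $\sigma$ divides $nh$.

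The first move is McMullen's change of splitting by a Dehn twist \cite{M07}.

\begin{lemma}\label{lemTwist}
Let $(\alpha_i,\beta_i)$ be a basis of $\Lambda_i$ with $0<\alpha_i\wedge v\leqslant\alpha_i\wedge\beta_i$, for $i=1,2$. Let $\delta\in\Z(\alpha_1+\alpha_2)$ satisfy $\alpha_i\wedge(v+\delta)>0$ for $i=1,2$. Then $(\langle\alpha_1,\beta_1+\delta\rangle,\langle\alpha_2,\beta_2+\delta\rangle,v+\delta)$ is a splitting of the same surface.
\end{lemma}
\begin{proof}
The slit torus $E_i$ consists of the parallelogram spanned by $\alpha_i$ and $v$, and of a possibly degenerate cylinder spanned by $\alpha_i$ and $\beta_i-v$. The two parallelograms form an annulus. Its universal cover is the strip between a periodic broken line with sides $\alpha_1,\alpha_2$ and the translate of this line by $v$. This is also its translate by $v+\delta$. We can therefore cut the annulus into the two parallelograms spanned by $\alpha_i$ and $v+\delta$, leaving the cylinders untouched.
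\end{proof}

We use two special cases. If $u$ is adapted and $k\in\Z$, we may add $k(w_1+w_2)$ to each of $x$, $t_1$ and $t_2$ in \eqref{coords}. We call this a \emph{twist}. It preserves the areas and the numbers $w_i$, $H_i$, $h$. Next, taking $\alpha_1=(1,0)$, $\alpha_2=(0,-1)$ and $\delta=(-1,1)$, we get the move
\begin{equation}\label{slide}
S(A_1,A_2;x,y)\longrightarrow S(A_1+1,A_2-1;x-1,y+1),
\end{equation}
valid for $1<x<A_2$ and $0<y<A_1$.

The second move, which we call \emph{reduction}, makes a direction adapted.

\begin{lemma}\label{lemRed}
Suppose that $h<H_1$, and let $q=\lceil h/H_2\rceil-1$. Then $X$ has a splitting for which $u$ is adapted, with
\[
h'=h-qH_2,\quad (w_1',H_1')=(w_1,H_1-qH_2),\quad (w_2',H_2')=(w_2+qw_1,H_2).
\]
\end{lemma}
\begin{proof}
The horizontal circles of $E_1$ with height in $(h,H_1)$ form a cylinder $C$. It is bounded by two loops $\gamma_0,\gamma_1$ of length $w_1$, one at each zero. A horizontal circle of $E_2$ with height in $(0,h')$ meets the slit $q+1$ times, and at each of them the corresponding leaf of $X$ makes one turn in $E_1$. These leaves form a cylinder $C'$ of height $h'$ and circumference $w_2+(q+1)w_1$, with $\gamma_0$ on one boundary and $\gamma_1$ on the other.

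Let $R\subset C'$ be a parallelogram with sides $\gamma_0$ and $\gamma_1$. Its other two sides are parallel saddle connections of height $h'$ joining the two zeroes. They bound the slit torus $R\cup C$, which occupies an angle $2\pi$ at each zero, so they define a splitting. The first torus has horizontal circumference $w_1$ and height $H_1-h+h'$. The second has horizontal circumference $w_2+qw_1$, and its area shows that its height is $H_2$.
\end{proof}

\section{Arithmetic of directions}\label{secArith}

\subsection{Cyclic splittings}
A splitting is \emph{cyclic} if both groups $\Z^2/\Lambda_i$ are cyclic. In the coordinates \eqref{coords}, this means that $\gcd(w_i,t_i,H_i)=1$ for $i=1,2$.

\begin{lemma}\label{lemCyc}
In any adapted direction, some twist yields a cyclic splitting. Every $X$ has a cyclic splitting.
\end{lemma}
\begin{proof}
A prime $\ell$ divides at most one of the numbers $\gcd(w_i,H_i)$. Suppose that it divides the first. We need $\ell\nmid t_1+kw_2$. If $\ell\nmid w_2$, this excludes only one class of $k$ modulo $\ell$. If $\ell\mid w_2$, then $\ell\nmid t_1$ because $\Lambda_1+\Lambda_2=\Z^2$, and every $k$ works. The Chinese remainder theorem gives the first assertion.

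For the second, take any splitting and a basis $(\alpha,\beta)$ of $\Lambda_1$ with $\alpha$ parallel to $v$. The direction of $\beta$ has $h<H_1$, so we can reduce and then twist.
\end{proof}

\subsection{The types of directions}
A cyclic splitting is \emph{exceptional} if $A_1,A_2$ are even and $B_1,B_2$ are odd. Whenever we invoke a direction of a given type, its existence comes from the following lemma.

\begin{lemma}\label{lemTypes}
Consider a cyclic splitting, an integer $r\geqslant1$, and coprime divisors $H_1$ of $A_1$ and $H_2$ of $A_2$. There is a direction of type $(r;H_1,H_2)$ if and only if, for every prime $\ell$, the exponents $e_i=\nu_\ell(H_i)$ satisfy the following conditions.
\begin{enumerate}
\item If $\ell$ divides exactly one of $r$ and $B_i$, then $e_i=0$.
\item If $\ell$ divides both and $\nu_\ell(r)\neq\nu_\ell(B_i)$, then $e_i=\min(\nu_\ell(r),\nu_\ell(B_i))$.
\item If $\nu_\ell(r)=\nu_\ell(B_i)>0$, then $e_i\geqslant\nu_\ell(B_i)$. For $\ell=2$ the inequality is strict unless $\nu_2(B_i)=\nu_2(A_i)$.
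\item If $\ell=2$, $r$ is odd and the splitting is exceptional, then $(e_1,e_2)\neq(0,0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $v_0=(1,0)$ and $\Lambda_i=\langle(A_i/B_i,0),(c_i,B_i)\rangle$. Since the splitting is cyclic, we may choose $c_i$ prime to $B_i$, and then $\Lambda_i=\Z(c_i,B_i)+A_i\Z^2$. For $u=\pm(k,r)$ with $k$ prime to $r$, we get
\[
H_i=\gcd(A_i,\ kB_i-rc_i).
\]
By the Chinese remainder theorem, we may choose $k$ separately modulo a large power of each prime $\ell$ dividing $rA_1A_2$.

Suppose that $\ell\mid r$. Then $k$ is any $\ell$-adic unit, and $\ell$ divides at most one $B_i$, in which case $c_i$ is a unit. Conditions (1) to (3) list the possible valuations. In (3), the restriction at $2$ holds because a difference of two units is even.

Suppose that $\ell\nmid r$. If $\ell\mid B_i$ then $e_i=0$. Otherwise $e_i=\min(\nu_\ell(A_i),\nu_\ell(k-\kappa_i))$ with $\kappa_i=rc_i/B_i$. If $\ell$ divides both areas and neither $B_i$, then $\kappa_1\not\equiv\kappa_2\bmod\ell$, because $\Lambda_1+\Lambda_2=\Z^2$. Thus all the allowed exponents occur, the only obstruction being that modulo $2$ one cannot avoid two distinct classes.
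\end{proof}

\begin{cor}\label{corStd}
Suppose that a direction has type $(r;A_1,1)$ and that $h<A_1$. Let $q=\lceil h\rceil-1$. In suitable coordinates, $X$ has a splitting $S(A_1-q,A_2+q;x,h-q)$. In particular every $X$ has a splitting of the form $S(A_1,A_2;x,y)$ with $0<y\leqslant1$.
\end{cor}
\begin{proof}
After reduction we have $w_1=H_2=1$, and a horizontal shear makes $t_2$ vanish. Every cyclic splitting has a direction of type $(B_1;A_1,1)$, for which $h=\sigma B_1/n<A_1$.
\end{proof}

\subsection{Twisting at one prime}

\begin{lemma}\label{lemPrime}
Consider a cyclic splitting, an adapted direction of type $(r;H_1,H_2)$, and a prime $\ell$.
\begin{enumerate}
\item Suppose that $\nu_\ell(\sigma)>\nu_\ell(w_1+w_2)$, and that $\ell$ divides neither of the numbers $\gcd(w_i,H_i)$. Then some twist yields a cyclic splitting in which $\sigma$ is replaced by a proper divisor.
\item Suppose that $\ell\nmid r\sigma$ and $\nu_\ell(B_1)>\nu_\ell(nH_1-r\sigma)$. Then some twist, possibly in another direction, yields a cyclic splitting with the same $\sigma$ and $B_2$, in which $B_1$ is replaced by a proper divisor.
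\end{enumerate}
\end{lemma}
\begin{proof}
In the coordinates \eqref{coords} we have
\[
\sigma=\gcd(nh,\ nx),\qquad \sigma B_i=\gcd\bigl(nhw_i,\ nxH_i-nht_i\bigr).
\]
A twist adds $kn(w_1+w_2)$ to $nx$, and $k(w_1+w_2)(nH_i-r\sigma)$ to $nxH_i-nht_i$. Choose $k$ prime to $\ell$ and divisible by a large power of every other prime factor of $r\sigma A_1A_2$. Then $\sigma$, $B_1$, $B_2$ and $\gcd(w_i,t_i,H_i)$ can only change at $\ell$.

In case (1) the splitting remains cyclic, and $\nu_\ell(\sigma)$ becomes $\nu_\ell(w_1+w_2)$, since $\ell\nmid n$.

In case (2), $\ell$ divides $B_1$, so it divides neither $B_2$ nor $H_1$. By Lemma~\ref{lemTypes} we can first change the direction so as to raise $\nu_\ell(H_2)$ to $\nu_\ell(A_2)$, keeping the rest of the type. It is still adapted, and now $\ell\mid w_1$ and $\ell\nmid w_2$. After the twist the splitting is cyclic, $\sigma B_2$ is prime to $\ell$ because it divides $nhw_2$, and $\nu_\ell(B_1)$ has become $\nu_\ell(nH_1-r\sigma)$.
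\end{proof}

\section{Two distinct branch points}\label{secTwo}
In this section $n\geqslant2$. We will bring $X$ to one of three models.

\subsection{Tight splittings}
\begin{defn}
A cyclic splitting is \emph{tight} if no twist yields a cyclic splitting in which either $\sigma$ is replaced by a proper divisor, or $\sigma$ is unchanged and $B_1,B_2$ are replaced by divisors, at least one of them proper. It is \emph{small} if it is tight and $\sigma B_1B_2\leqslant2$.
\end{defn}

We \emph{tighten} a cyclic splitting by performing such twists as long as possible. This preserves the areas and replaces $\sigma$ by a divisor. We write $g=\gcd(A_1,A_2)$.

\begin{lemma}\label{lemTight}
A tight splitting with $\sigma<n$ has the following properties.
\begin{enumerate}
\item The number $\sigma$ is prime to $A_1A_2$, and divides $w_1+w_2$ for every adapted direction.
\item If $B_1=B_2=1$ and the splitting is not exceptional, then $\sigma\leqslant2$.
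\item If $(r;H_1,H_2)$ is the type of an adapted direction and $\ell\nmid r$, then $\nu_\ell(B_i)\leqslant\nu_\ell(nH_i-r\sigma)$. In particular $B_1B_2$ divides $n-\sigma$.
\end{enumerate}
For (1) and (2), it suffices that no twist yields a cyclic splitting with $\sigma$ replaced by a proper divisor.
\end{lemma}
\begin{proof}
Every direction with $r=1$ is adapted. Let $\ell$ be a prime factor of $A_1A_2$. If it divides only one area, choose such a direction with $\ell\nmid H_1H_2$. If it divides both, choose $i$ with $\ell\nmid B_i$, and such a direction with $\nu_\ell(H_i)=\nu_\ell(A_i)$. In both cases $\ell\nmid w_1+w_2$, and Lemma~\ref{lemPrime}(1) shows that $\ell\nmid\sigma$. The same lemma now applies to every adapted direction and every prime factor of $\sigma$. This proves (1).

For (2), apply (1) to the type $(1;A_1/g,A_2/g)$, for which $w_1+w_2=2g$. The first part of (3) is Lemma~\ref{lemPrime}(2). For the second, use the type $(1;1,1)$, or the types $(1;1,2)$ and $(1;2,1)$ if the splitting is exceptional.
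\end{proof}

In particular, a small splitting with $\sigma=2$ has $n$, $A_1$ and $A_2$ odd, and one with $B_1B_2=2$ has $n$ odd.

\begin{lemma}\label{lemSmall}
A tight splitting is small if $2\sigma\leqslant n$. It is also small if $\sigma=n-1$ and it is not exceptional.
\end{lemma}
\begin{proof}
We use Lemma~\ref{lemTight} throughout. If $\sigma=n-1$ then $B_1=B_2=1$, and (2) concludes. Suppose that $2\sigma\leqslant n$, so that all directions with $r\leqslant2$ are adapted. We may assume that $B_2$ is odd. There is a direction with $r=2$ and $H_2=1$, so $B_2$ divides $n-2\sigma$ as well as $n-\sigma$. Hence $B_2=1$.

If $B_1$ is odd, then likewise $B_1=1$. The type $(r;A_1/g,A_2/g)$ exists for $r=1$ or $r=2$, so $\sigma$ divides $2g$, and $\sigma\leqslant2$.

Suppose that $B_1$ is even. Then $n$ and $\sigma$ are odd, and the type $(1;1,1)$ shows that $\sigma\mid A_1+A_2$. If the type $(2;2,1)$ exists, then also $\sigma\mid A_1/2+A_2$, so $\sigma=1$. Then $B_1$ divides $n-1$, and the adapted type $(n-2;1,1)$ shows that $B_1=2$.

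If the type $(2;2,1)$ does not exist, then $\nu_2(B_1)=1$ and $4\mid A_1$. The type $(2;4,1)$ shows that the odd part of $B_1$ divides $4n-2\sigma$. As it divides $n-\sigma$, we get $B_1=2$. Finally $\sigma$ divides $A_1+A_2/2$ if $A_2$ is even, by the type $(1;1,2)$, and it divides $2g$ if $A_2$ is odd, by the type $(2;A_1/g,A_2/g)$. In both cases $\sigma=1$.
\end{proof}

\subsection{Existence of small splittings}

\begin{prop}\label{propSmall}
The surface $X$ has a small splitting.
\end{prop}
\begin{proof}
Suppose that it has none. By tightening and Lemma~\ref{lemSmall}, every cyclic splitting has $\sigma>n/2$. It also has $\sigma\geqslant3$, since for $\sigma=2$ and $n=3$ a tight splitting has odd areas and is small. Call a cyclic splitting \emph{short} if $\sigma<n$. Short splittings exist by Corollary~\ref{corStd}. A proper divisor of their $\sigma$ would be less than $n/2$, so they all satisfy (1) and (2) of Lemma~\ref{lemTight}.

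\emph{No short splitting is exceptional.} Otherwise, tighten one that is. It remains exceptional. The types $(1;2,1)$ and $(1;1,2)$ show that $\sigma$ divides $A_1/2+A_2$ and $A_1+A_2/2$, hence $3A_1/2$. Thus $\sigma=3$, $n\in\{4,5\}$ and $B_1=B_2=1$. If $4\mid A_1$, the type $(1;4,1)$ gives $3\mid A_1$, which is impossible. If $A_1$ has an odd prime factor $m$, reduction in a direction of type $(2;m,1)$ gives $nh'=6-n$. Lemma~\ref{lemCyc} then gives a cyclic splitting with $\sigma\leqslant2$, which is impossible too. Hence $A_1=2$, and symmetrically $A_2=2$.

A direction of type $(1;2,1)$ provides coordinates in which the splitting is $S(2,2;3k/n,3/n)$ with $k$ odd, and a shear lets us choose any odd $k$. If $n=5$, the move \eqref{slide} turns $S(2,2;\frac95,\frac35)$ into $S(3,1;\frac45,\frac85)$. This splitting has $\sigma=4$ and $B_1=B_2=1$, contradicting Lemma~\ref{lemTight}(2). If $n=4$, a horizontal twist followed by a shear turns $S(2,2;\frac34,\frac34)$ into $S(2,2;\frac32,\frac34)$. Then \eqref{slide} gives $S(3,1;\frac12,\frac74)$, which has $\sigma=1$. This proves the claim.

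Now take a tight splitting whose $\sigma$ is smallest among all cyclic splittings. By Lemma~\ref{lemTight}(2) we may assume that $B_1$ has a prime factor $\ell$. Then $\ell\leqslant n-\sigma<n/2$. If $\ell=2$, reduce in a direction with $r=2$, $H_1$ even and $H_2=1$. We get $nh'=2\sigma-n<\sigma$, and Lemma~\ref{lemCyc} contradicts minimality.

If $\ell$ is odd, take a direction $u$ of type $(\ell;\ell,1)$. Its height $h=\ell\sigma/n$ is less than $\ell$ and is not an integer. Reduce, then twist to a cyclic splitting. We obtain $H_1'=\ell-q$, $H_2'=1$ and $nh'=\ell\sigma-qn<n$, where $q=\lfloor h\rfloor$. Since $\sigma'$ divides $nh'$ and exceeds $n/2$, we have $\sigma'=nh'$, and the new splitting is short. It is not exceptional, so the type $(1;1,1)$ shows that $\sigma'$ divides $d=w_1'(\ell-q)+w_2'$. The direction $u$ shows that $\sigma'$ divides $w_1'+w_2'$. As $\sigma'$ is prime to $w_1'$, it divides $\ell-q-1$. But $0\leqslant\ell-q-1<n/2<\sigma'$, so $q=\ell-1$. Then $\sigma'=n-\ell(n-\sigma)<\sigma$, a contradiction.
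\end{proof}

\subsection{The three models}

\begin{prop}\label{propModels}
Let $M=d-1$. In suitable coordinates $X$ has a splitting with $\Lambda_2=\Z^2$ of one of the following forms:
\begin{itemize}
\item[(I)] $\Lambda_1=M\Z\times\Z$ and $v=(1/n,0)$;
\item[(II)] $\Lambda_1=M\Z\times\Z$ and $v=(2/n,0)$, with $n$ odd and $d$ even;
\item[(III)] $\Lambda_1=\langle(M/2,0),(1,2)\rangle$ and $v=(1/n,0)$, with $n$ and $d$ odd.
\end{itemize}
\end{prop}
\begin{proof}
It suffices to find a small splitting with $A_2=1$. Indeed, after taking $v_0=(1,0)$ and applying a horizontal shear, the cases $(\sigma,B_1)=(1,1)$, $(2,1)$ and $(1,2)$ give the three models. Start with a small splitting, labelled so that $B_2=1$.

Suppose first that $B_1=1$ or that $A_2$ is even. Then $r=(nA_2-1)/\sigma$ is an integer prime to $A_2B_1$, so the type $(r;1,A_2)$ exists. It has $h=A_2-1/n$. Reduction, with the tori exchanged, gives a cyclic splitting with $A_2'=1$ and $nh'=n-1$. After tightening, $\sigma$ divides $n-1$, so the splitting is small by Lemma~\ref{lemSmall}.

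Suppose now that $B_1=2$ and that $A_2\geqslant3$ is odd. Then $\sigma=1$ and $n$ is odd. Let $\ell$ be a prime factor of $A_2$. If $\ell\nmid2n+1$, use the type $(2n+1;1,\ell)$. Otherwise use the type $(2n+2;2,\ell)$, which exists because $4\mid2n+2$. In both cases $2<h<3$, and reduction gives $H_2'=\ell-2$ and $nh'\leqslant2$. The new area $A_2'=A_2(\ell-2)/\ell$ is odd and less than $A_2$. Twist to a cyclic splitting and tighten. As $\sigma\leqslant2$ and $n$ is odd, the result is small by Lemma~\ref{lemSmall}, and it has $B_2=1$ because $A_2'$ is odd. We conclude by induction on $A_2$.
\end{proof}

By Lemma~\ref{lemN}, model (I) has $N=2n$, and models (II) and (III) have $N=n$. For each $d\geqslant2$ and $N\geqslant3$ there is thus exactly one model with invariants $(d,N)$. This proves Theorem~\ref{thClass} for $N\geqslant3$.

\section{A single branch point}\label{secOne}
In this section $n=1$, so that $N\in\{1,2\}$.

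\subsection{Triples}
Let $a,b,c$ be positive integers with sum $d-1$. By \eqref{slide}, the splittings
\begin{equation}\label{triple}
S(a+y,\ c+x;\ x,y),\qquad x,y\geqslant1\text{ integers},\quad x+y=b+1,
\end{equation}
all define the same surface, which we denote by $[a,b,c]$. For $y=1$ we get $S(a+1,b+c;b,1)$, which has $\sigma=B_1=1$ and $B_2=\gcd(b,c)$.

\begin{lemma}\label{lemTriples}
Every orbit contains a surface $[a,b,c]$. This surface has $N=1$ if and only if $a\equiv b\equiv c\bmod2$. It lies in the $\SL\Z$-orbit of $[c,a,b]$, and its mirror image lies in that of $[a,c,b]$.
\end{lemma}
\begin{proof}
Corollary~\ref{corStd} gives a splitting $S(A_1,A_2;x,1)$. Since the slit is embedded, $A_1\geqslant2$ and $A_2\nmid x$. A shear makes $0<x<A_2$, and we obtain $[A_1-1,x,A_2-x]$. For $S(a+1,b+c;b,1)$ we have $\xi\equiv(a,b+c+1)$, and Lemma~\ref{lemN} gives the second assertion.

A quarter turn and an exchange of the tori take $S(a+b,c+1;1,b)$ to $S(c+1,a+b;-b,1)$, which shears to $S(c+1,a+b;a,1)$. A reflection takes $S(a+1,b+c;b,1)$ to $S(a+1,b+c;-b,1)$, which shears to $S(a+1,b+c;c,1)$.
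\end{proof}

Thus $(d,N)$ determines the number of odd entries of the triple. The pairs $(d,N)$ with $N\leqslant2$ for which no triple exists are exactly the six listed in Theorem~\ref{thClass}.

If there are at least two odd entries, $[d-3,1,1]$ has the same invariants as $[a,b,c]$. Otherwise $[d-5,2,2]$ does. Both of these surfaces are $\SL\Z$-equivalent to their mirror images. It therefore suffices to show that there is a single $\GL\Z$-orbit with given invariants, and for this purpose we may permute the entries of a triple freely.

\begin{lemma}\label{lemDown}
Consider a cyclic splitting with $\sigma=B_1=1$, and let $1\leqslant r<A_1$ be prime to $A_1B_2$. Then the orbit of $X$ contains a triple with first entry $A_1-r$.
\end{lemma}
\begin{proof}
Apply Corollary~\ref{corStd} to a direction of type $(r;A_1,1)$.
\end{proof}

\subsection{At least two odd entries}
\begin{prop}\label{propOdd}
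For each $d$, the triples with at least two odd entries lie in a single $\GL\Z$-orbit.
\end{prop}
\begin{proof}
Let $b$ and $c$ be odd. The splitting $S(a+1,b+c;b,1)$ has $A_2$ even and $B_2$ odd. It thus has an adapted direction of type $(1;1,2)$, for which $nH_2-r\sigma=1$. Applying Lemma~\ref{lemPrime}(2) repeatedly, we reach a cyclic splitting with the same areas and $\sigma=B_1=B_2=1$.

Apply Lemma~\ref{lemDown} with $r=a$ if $a$ is odd, and with $r=a-1$ if $a$ is even. We get a triple with first entry $1$ or $2$ respectively. Its other entries are odd, since the number of odd entries is invariant. Repeating the first step, we reach $\sigma=B_1=B_2=1$ with $A_1=2$ if $d$ is even and $A_1=3$ if $d$ is odd. Now exchange the tori and apply Lemma~\ref{lemDown} with $r=1$. The last two entries of the resulting triple have sum $2$ or $3$. Up to permutation, it is $[d-3,1,1]$ if $d$ is even and $[d-4,1,2]$ if $d$ is odd.
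\end{proof}

\subsection{At least two even entries}
\begin{prop}\label{propEven}
Every triple with at least two even entries lies in the $\GL\Z$-orbit of $[d-5,2,2]$.
\end{prop}
\begin{proof}
Choose $[a,b,c]$ in the orbit with $a$ and $b$ even and $a$ as small as possible. If an odd prime $\ell$ divides $a$ but not $b$, Lemma~\ref{lemDown} with $r=\ell$ gives the smaller even entry $a+1-\ell$. Therefore $b-1$ is prime to $a$. Lemma~\ref{lemDown}, applied to $[b,c,a]$ with $r=b-1$, then gives the entry $2$.

Changing notation, we may thus start from $[a,b,2]$ with $b$ even. By \eqref{triple} it has the splitting $S(d-4,4;2,b-1)$, for which
\[
\sigma=1,\qquad B_1=\gcd(a,b-1),\qquad B_2=2.
\]
We can arrange that some prime factor $m$ of $d-4=a+b-1$ does not divide $B_1$. If $a$ is odd, take $m=2$. If $a$ is even, take any prime factor $m$. It cannot divide both $\gcd(a,b-1)$ and $\gcd(b,a-1)$, and we exchange $a$ and $b$ if necessary.

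There is an adapted direction of type $(1;m,1)$, with $nH_1-r\sigma=m-1$. If $m$ is odd there is also one of type $(2;m,4)$, with $nH_1-r\sigma=m-2$. A prime factor of $B_1$ is odd, and fails to divide one of the numbers so obtained. Applying Lemma~\ref{lemPrime}(2) repeatedly, we reach $B_1=1$. Lemma~\ref{lemDown} with $r=1$ now gives a triple with first entry $d-5$. It has at least two even entries, so it is $[d-5,2,2]$.
\end{proof}

This completes the proof of Theorem~\ref{thClass}, and hence of Corollary~\ref{corParity}.

\section{The action on Weierstrass points}\label{secW}

\subsection{An upper bound}
Let $G$ be the group of permutations of the six Weierstrass points induced by the affine group of $X$. An affine map descends to a linear automorphism of $E$ preserving $\{\pm P\}$. Hence $G$ lies in the group $\widehat G$ of permutations that preserve the partition into fibres of $\pi$ and, when $N$ is even, stabilise the fibre over $\frac N2P$. The last column of the following table gives the sizes of the orbits of $\widehat G$ on the fifteen pairs of Weierstrass points.
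\[
\begin{array}{cc|c|c}
d & N & \widehat G & \text{orbits}\\ \hline
\text{odd} & \text{odd} & \mathfrak S_3\times\mathfrak S_3 & 3,3,9\\
\text{odd} & \text{even} & \mathfrak S_3\times\mathfrak S_2 & 1,2,3,3,6\\
\text{even} & \text{odd} & \mathfrak S_2\wr\mathfrak S_3 & 3,12\\
\text{even} & \text{even} & \mathfrak S_2\times(\mathfrak S_2\wr\mathfrak S_2) & 1,2,4,8
\end{array}
\]

\begin{prop}\label{propOrbits}
The groups $G$ and $\widehat G$ have the same orbits on pairs, with two exceptions. If $d=2$ and $N$ is odd, the orbit of size $12$ splits in two. If $(d,N)=(6,2)$, the orbit of size $8$ splits in two.
\end{prop}

By Theorem~\ref{thClass} we may compute with any surface having the given invariants. As is done for $\mathcal H(2)$ in \cite{GP,LF}, we produce elements of $G$ by multitwists. In an adapted direction $u$, the surface decomposes into cylinders $C_1\subset E_1$, $C_2\subset E_2$ and $C_3$, with moduli
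\[
\Bigl(\frac{H_1-h}{w_1},\ \frac{H_2-h}{w_2},\ \frac{h}{w_1+w_2}\Bigr).
\]
The first two may be degenerate. The core of $C_3$ contains the Weierstrass point of class $w_iu$ of each $E_i$, and the core of $C_i$ contains the other two points of $E_i$. A Dehn twist exchanges the two points on the core. The smallest affine multitwist therefore exchanges them in exactly those cylinders whose modulus has the least $2$-adic valuation. We list moduli up to a common factor.

\subsection{The case $n\geqslant2$}
We use the models of Proposition~\ref{propModels}. Let $p_{10},p_{01},p_{11}$ be the Weierstrass points of $E_2$, with indices modulo $2$. In models (I) and (II), let $p'_{10},p'_{01},p'_{11}$ be those of $E_1$, in the basis $(M,0),(0,1)$. In these two models the horizontal shear by $M$ preserves the splitting and induces
\[
\theta=(p'_{01}\,p'_{11})(p_{01}\,p_{11})^M.
\]

\subsubsection{Model (I)}
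We obtain the following elements of $G$.
\[
\begin{array}{l|c|c}
\text{direction} & \text{moduli} & \text{permutation}\\ \hline
(0,1) & (nM-1,\ n-1,\ 1/2) & (p_{01}\,p'_{01})\\
(1,n),\ d\text{ odd} & (0,\ 0,\ 1) & (p_{1n}\,p'_{10})\\
(M,2),\ d\text{ even} & (nM-2,\ n-2,\ 1) & (p_{10}\,p'_{10})\,\theta^n
\end{array}
\]
With $\theta$, they generate a group of order $12$ if $d$ is odd and $16$ if $d$ is even. Thus $G=\widehat G$.

\subsubsection{Model (II)}
The direction $(0,1)$ has moduli $(nM-2,n-2,1)$, which are all odd, and gives $(p_{01}\,p'_{01})(p_{10}\,p_{11})(p'_{10}\,p'_{11})$. With $\theta$, it generates a group of order $12$. This group induces $\mathfrak S_3$ on the three fibres, and has orbits of sizes $3,6,6$ on pairs.

If $d\geqslant4$, choose $a\in\{1,3\}$ with $d-a\equiv3\bmod4$. The splitting $S(a,d-a;2/n,2/n)$ has $N=n$. Its horizontal moduli are
\[
\Bigl(na-2,\ \frac{n-2}{d-a},\ \frac{2}{d-a+1}\Bigr),
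\]
and only the last has negative valuation. Hence $G$ contains a transposition, necessarily within a fibre, and $G=\widehat G$.

If $d=2$, write $E=\C/\Lambda$ and $X=\{y^2=\wp(P)-\wp(z)\}$. Let $\epsilon_1,\epsilon_2,\epsilon_3$ be the points of order two of $E$. Let $f_j$ be the square root of $\wp-\wp(\epsilon_j)$ with residue $1$ at the origin. It is an odd meromorphic function on $\C/2\Lambda$. Since $N$ is odd, $P$ has a unique lift $\widetilde P$ of odd order in $\C/2\Lambda$. The Weierstrass points split into the two triples
\[
\{(\epsilon_j,f_j(\widetilde P))\}_j\quad\text{and}\quad\{(\epsilon_j,-f_j(\widetilde P))\}_j .
\]
This partition does not depend on the signs of $P$ and $y$, and varies continuously along the $\SL\R$-orbit. It is therefore preserved by $G$, which has order exactly $12$.

\subsubsection{Model (III)}
The fibre over the origin consists of $p_{10}$ and two points of $E_1$. Let $p'$ be the third point of $E_1$. The two directions $(\frac{n\pm1}2,n)$ have moduli $(0,0,1)$, and give $(p'\,p_{01})$ and $(p'\,p_{11})$. Thus $G$ contains one factor of $\widehat G$.

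The direction $(\frac{n-1}2,n-2)$ has moduli $(2/M,\,2,\,(n-2)/d)$. As $M$ is even, its multitwist exchanges the two points of $E_1$ over the origin. The direction $(1,2)$ has moduli $(nM-2,n-2,1)$, and exchanges $p_{10}$ with one of them. Hence $G=\widehat G$.

\subsection{The case $n=1$}
By the proof of Lemma~\ref{lemTwist}, the surface $[a,b,c]$ consists of two triangles with sides parallel to $(1,0)$, $(1,-1)$, $(0,1)$, joined by three cylinders in these directions, with primitive core vectors and areas $a,b,c$. Each cylinder contains two Weierstrass points, which we call $a_1,a_2$, then $b_1,b_2$, then $c_1,c_2$.

In the direction of the first cylinder, the rest of the surface is a single \emph{long} cylinder. Their moduli are $a$ and $1/(d-a)$. The long core passes through one point $b_i$ and one point $c_j$. The multitwist $T_a$ exchanges these two points, and it exchanges $a_1$ and $a_2$ if and only if $a$ is odd and $d$ is even. We define $T_b$ and $T_c$ similarly.

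The long cores of $T_a$ and $T_c$ cross the second cylinder along segments with the same endpoints, and with holonomies $(b,0)$ and $(0,b)$. These differ by $b$ times the core vector, so the two cores contain the same point $b_i$ if and only if $b$ is even. The same holds for the other two cylinders. With suitable labels we obtain the following table.
\[
\begin{array}{c|ccc}
(a,b,c)\bmod2 & T_a & T_b & T_c\\ \hline
(1,1,1) & (a_1a_2)(b_2c_1) & (b_1b_2)(c_2a_1) & (c_1c_2)(a_2b_1)\\
(0,1,1) & (b_2c_1) & (c_2a_1) & (a_1b_1)\\
(0,0,0) & (b_1c_1) & (c_1a_1) & (a_1b_1)\\
(1,0,0) & (a_1a_2)(b_1c_1) & (c_1a_1) & (a_2b_1)
\end{array}
\]
In the first row, the group generated has orbits of sizes $3$ and $12$ on pairs. In the second it has order $12$, so it is $\widehat G$.

In the third row $P=0$, and the multitwists generate the factor of $\widehat G$ that permutes the three points not above the origin. Consider the splitting $S(d-4,4;2,1)$ and the two directions $(2(d-4)\pm2,\,d-4)$, which lie in $\Lambda_1\cap\Lambda_2$. They have moduli $(d-6,2,1)$ and are congruent to $v$ modulo $2$. Each multitwist exchanges the point of $E_1$ above the origin with a point of $E_2$. These two points of $E_2$ are distinct, because the two vectors differ by $(4,0)$. Hence $G=\widehat G$.

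In the last row, the multitwists generate the subgroup of index two of $\widehat G$ that fixes both points $b_2,c_2$ above $P$. It has five orbits on pairs. If $d\geqslant8$, write $d=A_1+A_2$ with $A_1,A_2\geqslant3$ odd and coprime. The splitting $(\Z\times A_1\Z,\ \Z\times A_2\Z,\ (1,2))$ has $N=2$, and horizontal moduli $(A_1-2,A_2-2,1)$. Its multitwist exchanges the two points of class $(1,0)$, which lie above $P$. Hence $G=\widehat G$. The following lemma completes the proof of Proposition~\ref{propOrbits}.

\begin{lemma}
If $(d,N)=(6,2)$, then $G$ fixes both Weierstrass points above $P$.
\end{lemma}
\begin{proof}
Consider the permutations of $\mathbb P^1(\mathbb F_5)$ given by
\[
g_0(z)=2z,\qquad g_1(z)=\frac{3(z-1)}{2-z},\qquad g_2(z)=1-z,\qquad g_3(z)=\frac{-z}{z+1}.
\]
They satisfy $g_0g_1g_2g_3=1$ and generate $\Gamma=\mathrm{PGL}_2(\mathbb F_5)$. Their cycle types are $(4,1,1)$, $(2,2,2)$, $(2,2,1,1)$ and $(2,2,1,1)$. They define a cover of degree six $Q\to E/\{\pm1\}$, branched over the four corners, and $Q$ is a sphere.

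The normalised fibre product $X$ of $Q$ and $E$ is a double cover of $Q$, branched at the six points that correspond to fixed points of the $g_j$. It lies in $\mathcal H(1,1)$, with both zeroes above the corner of $g_0$. The monodromy group of $X\to E$ has index at most two in $\Gamma$, so it is primitive and $d=6$. The corner with no Weierstrass point above it is that of $g_1$, so $N=2$. The Weierstrass points above $P$ correspond to the fixed points $0$ and $\infty$ of $g_0$.

An affine map of $X$ descends to $Q$ and to $E/\{\pm1\}$, where it fixes the corner of $g_0$. After an isotopy it is the identity near this corner. It then induces a permutation of a nearby fibre that normalises $\Gamma$ and commutes with $g_0$. The group $\Gamma$ is its own normaliser in $\mathfrak S_6$, and the centraliser of $g_0$ in $\Gamma$ is $\langle g_0\rangle$. Hence this permutation fixes $0$ and $\infty$.
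\end{proof}

\section{Counting the echoes}\label{secEchoes}

\subsection{Covers and translations}
We recall the dictionary of \cite[Section 3]{LF}. A cover $Y\to X$ of genus three is unramified of degree two. These covers correspond to the fifteen pairs of Weierstrass points, equivariantly under the affine group. The cover attached to a pair is dual to a simple closed curve through its two points that is invariant under the hyperelliptic involution. Let $\Tr(Y)$ be the group of translations of $Y$.

\begin{lemma}\label{lemTr}
The order of $\Tr(Y)$ divides $8$. It equals $2$ unless $d=2$ and the pair defining $Y$ is a fibre of $\pi$.
\end{lemma}
\begin{proof}
The surface $Y$ has four simple zeroes, and $\Tr(Y)$ acts freely on the eight rightward horizontal separatrices. Suppose that it is larger than the deck group. In a $2$-group a proper subgroup is properly contained in its normaliser, so some translation of $X$ of order two lifts to $Y$. The quotient of $X$ by this translation is a torus whose lattice contains $\Z^2$. Hence $d=2$, and the translation is the deck transformation of $\pi$. It preserves the pair defining $Y$, which is therefore a fibre.
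\end{proof}

\subsection{The number of echoes}
We can now prove Theorem~\ref{thEchoes}.

\begin{proof}
Pairs in the same $G$-orbit give the same echo. By Proposition~\ref{propOrbits}, it suffices to prove the converse. Suppose that two covers $Y_1$ and $Y_2$ generate the same curve. Then there is an affine homeomorphism $Y_1\to Y_2$, and it conjugates their translation groups. If these have order two, it descends to an affine map of $X$ that takes one pair to the other.

By Lemma~\ref{lemTr}, we are left with the case where $d=2$ and both pairs are fibres. If $N$ is odd, the three fibres form one orbit. If $N$ is even, we use model (I), in which $\Lambda_1=\Lambda_2=\Z^2$. There are two orbits, represented by the fibres $\{p_\lambda,p'_\lambda\}$ for $\lambda=(1,0)$ and $\lambda=(0,1)$. We must show that the corresponding covers $Y_\lambda$ generate different curves.

The cover $Y_\lambda$ is the fibre product over $E$ of $X$ and $E_\lambda=\R^2/L_\lambda$, where $L_\lambda=\Z\lambda+2\Z^2$. Its absolute periods form the lattice $L_\lambda$, and its relative periods the lattice $L=\frac1n\Z\times\Z$. If $n$ is even, the group $L/L_\lambda$ is cyclic for $\lambda=(0,1)$ but not for $\lambda=(1,0)$, and we are done.

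If $n$ is odd, $\Tr(Y_\lambda)$ acts on $E_\lambda$ through $L/L_\lambda$, which has order $2n$, with a kernel of order two. Being a $2$-group, it has order four, so it is the deck group of $Y_\lambda\to E$. The quotients by its three involutions are $E_\lambda$, $X$, and the surface with splitting $(\Z^2,\Z^2,v-\lambda)$. By Lemma~\ref{lemN}, this last surface has $N=n$ for $\lambda=(1,0)$ and $N=2n$ for $\lambda=(0,1)$. The two curves are therefore distinct.
\end{proof}

We finally deduce Corollary~\ref{corSTS}.

\begin{proof}
The primitive surfaces with $d\geqslant6$ tiles are those with invariants $(d,1)$ or $(d,2)$, so they form two orbits by Theorem~\ref{thClass}. By Lemma~\ref{lemTr}, each of their covers $Y$ of genus three determines the surface $X=Y/\Tr(Y)$ and the covering map. The $\SL\Z$-orbits of these covers thus correspond to the $G$-orbits of pairs for the two values of $N$. There are $3+5$ of them if $d$ is odd, $2+4$ if $d\geqslant8$ is even, and $2+5$ if $d=6$.
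\end{proof}

\end{document}
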